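\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Diff}{\operatorname{Diff}}

\begin{document}

\title[Effective boundedness]{Effective boundedness of stable varieties}
\author{Claude}
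\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

To construct a moduli space of canonically polarized varieties one needs an
integer $\nu$ such that $\nu K_X$ is very ample on all of them. For
nonsingular varieties with a fixed Hilbert function this integer is provided
by Matsusaka's theorem, and Siu \cite{siu} gave a formula for it. The compact
moduli space also contains stable varieties, on which $K_X$ is only
$\QQ$-Cartier. Karu \cite{karu} deduced from the minimal model program that
$\nu$ exists for the smoothable ones. By the work of Alexeev \cite{ale} for
surfaces, and of Hacon, McKernan and Xu \cite{hmx3} in general, it exists for
all stable varieties of given dimension $n$ and volume $K_X^n$.

These theorems do not say how to find $\nu$. The proof of the general one
extracts subsequences from a hypothetical unbounded sequence, both in its last
step and in the chain conditions on which it rests. One can list families of
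stable varieties of a given volume one after another, but nothing in the proof
tells us when the list is complete. In this paper we show that $\nu$ can be
computed, by a single algorithm for all dimensions and volumes. We make no
smoothability assumption, and we allow boundaries with coefficients in
\[ \Phi(d)=\Big\{\,1-\frac{j}{dm}\ :\ m\geq 1,\ 0\leq j\leq d\,\Big\}. \]
This set contains the standard coefficients $1-1/m$ and all multiples of $1/d$
in $[0,1]$.

\begin{thm}\label{thm-main}
There is an algorithm which, given positive integers $n,d$ and a rational
number $v>0$, computes
\begin{enumerate}
\item an integer $\nu>0$ such that $\nu(K_X+\Delta)$ is a very ample Cartier
divisor for every stable pair $(X,\Delta)$ of dimension $n$ and volume $v$
with coefficients in $\Phi(d)$;
\item a constructible set of systems of equations, defined over $\QQ$, whose
complex points give exactly these pairs, up to isomorphism.
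\end{enumerate}
\end{thm}

Let $\Vol(n,d)$ be the set of volumes of normal irreducible stable pairs of
dimension $n$ with coefficients in $\Phi(d)$. It satisfies the descending
chain condition \cite{hmx2}. The proof of Theorem~\ref{thm-main} makes this
statement effective as well.

\begin{thm}\label{thm-vol}
There is an algorithm which, given $n,d$ and a rational number $v\geq 0$,
decides whether $v\in\Vol(n,d)$ and computes $\eta>0$ such that
$\Vol(n,d)\cap(v,v+\eta]=\emptyset$. It also computes $m=m(n,d)$ such that
$|\lfloor m(K_X+\Delta)\rfloor|$ is birational for every normal irreducible
stable pair of dimension $n$ with coefficients in $\Phi(d)$.
\end{thm}

The same is then true of the ascending chain condition for log canonical
thresholds.

\begin{cor}\label{cor-lct}
Given $n,d$ and a rational number $0<t_0\leq 1$, one can compute $\delta>0$
with the following property. If $(X,\Delta)$ is log canonical of dimension $n$
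with coefficients in $\Phi(d)$, and $G$ is an effective integral
$\QQ$-Cartier divisor, then $\operatorname{lct}(X,\Delta;G)$ does not lie in
$(t_0-\delta,t_0)$.
\end{cor}

The algorithms contain exhaustive searches, and we obtain neither a closed
formula for $\nu$ nor a bound on the running time. We use the qualitative
theorems of \cite{hmx2,hmx3}, so this is not a new proof of them. We also use
the existence of good minimal models, which is classical for $n\leq 3$ and is
proved in general in the recent preprints \cite{oai,hjl}.

For surfaces, Alexeev and Mori \cite{am} gave an explicit lower bound for the
volume, and Rana and Urz\'ua \cite{ru} gave explicit bounds for a
T-singularity on a non-rational stable surface. Algorithms for the minimal
model program of a single variety are studied in \cite{lazic,yas}. We know of
no earlier computable bound valid for all stable varieties of a dimension
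$n\geq 3$.

\subsection{Sketch of the proof.}
As in \cite{ale,hmx1,hmx3}, we first bound the pairs birationally, and then
study toroidal blowups of a bounded model.

For the first step we bound the Seshadri constant of $K_X+\Delta$ at a very
general point from below, explicitly in terms of its volume and of the
smallest volumes in lower dimensions (Theorem~\ref{thm-sesh}). In \cite{hmx2}
the corresponding step uses subadjunction, which brings in all log canonical
thresholds as coefficients. We avoid this as follows. If the Seshadri constant
is too small, the base loci of divisors with high multiplicity at a point are
the fibers of a fibration. This idea, and the differentiation lemma behind it,
are due to Ein, K\"uchle and Lazarsfeld \cite{ekl}, Hwang and Keum \cite{hk}
and Nakamaye \cite{nak}; see also \cite{ai,bal}. The estimate for the degree
of the fibers is that of Faltings' product theorem \cite{fal}. We then compute
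the degree of a sheaf of jets, using the generic semipositivity theorem of
Campana and P\u aun \cite{cp}, and find that a multiple of the log canonical
divisor dominates the relative one. (Jet estimates are also the main tool in
the proof of nonvanishing in \cite{oai,hjl}.) Semipositivity for stable
families now shows that the fibers cannot have small degree.

For the second step we do not try to bound the valuations that define $X$. We
show instead that for each $\eta>0$ there is a normal crossing model of
computable complexity whose volume exceeds that of $(X,\Delta)$ by at most
$\eta$. The volumes of all models of this complexity form a finite set, which
we can compute. We decrease $\eta$ until this set misses the interval
$(v,v+\eta]$. This happens eventually, by the descending chain condition, and
we can see when it does. At that point the model has volume exactly $v$, and
$(X,\Delta)$ is its log canonical model. Koll\'ar's gluing theorem takes care
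of the non-normal pairs.

\section{Preliminaries}

The ground field is $\CC$. The bounds then hold over any algebraically closed
field of characteristic zero. All boundaries have rational coefficients, and
we use the terminology of \cite{kol1}.

\begin{dfn}
A stable pair is a projective semi-log-canonical pair $(X,\Delta)$ of pure
dimension $n$, not necessarily connected, such that $K_X+\Delta$ is ample. Its
volume is $(K_X+\Delta)^n$. An snc pair $(W,\Gamma)$ consists of a nonsingular
irreducible projective variety and a divisor with coefficients in $[0,1]$ and
simple normal crossing support.
\end{dfn}

Suppose that $X$ is normal and irreducible, and that $W$ is a nonsingular
projective variety birational to $X$, not necessarily dominating it. We write
$M_W$ for the sum of the strict transform of $\Delta$ and all prime divisors
of $W$ that are exceptional over $X$. Since $(X,\Delta)$ is log canonical,
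\begin{equation}\label{eq-incl}
H^0(X,m(K_X+\Delta))\subset H^0(W,m(K_W+M_W))
\end{equation}
for divisible $m$. If $\pi:W\to X$ is a log resolution, then
$K_W+M_W-\pi^*(K_X+\Delta)$ is effective and exceptional.

\subsection{Minimal models and stable families}
We use the following known results.

\begin{thm}[\cite{oai,hjl}]\label{thm-gmm}
A log canonical pair, projective over a quasi-projective variety $T$, whose
log canonical divisor is pseudo-effective over $T$, has a good minimal model
over $T$.
\end{thm}

In particular, if $(W,\Gamma)$ is an snc pair of dimension $n$ with
coefficients in $\Phi(d)$ and $K_W+\Gamma$ is big, then it has a log canonical
model, and $\vol(K_W+\Gamma)\in\Vol(n,d)$.

\begin{thm}[{\cite[Theorem 1.3]{hmx2}}]\label{thm-dcc}
The set $\Vol(n,d)$ satisfies the descending chain condition.
\end{thm}

\begin{thm}[{\cite[Theorem 5.13]{kol1}}]\label{thm-glue}
Normalization gives a bijection between stable pairs $(X,\Delta)$ and data
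$(\bar X,\bar D,\bar\Delta,\tau)$. Here $(\bar X,\bar D+\bar\Delta)$ is a
normal stable pair, $\bar D$ is reduced with normalization $\bar D^\nu$, and
$\tau$ is an involution of $(\bar D^\nu,\Diff\bar\Delta)$ that is not the
identity on any component.
\end{thm}

\begin{thm}\label{thm-family}
A family of stable pairs over a dense open subset of a projective variety $T$
extends, after a generically finite base change $T'\to T$ with $T'$
nonsingular and projective, to a stable family $(Y,\Delta_Y)\to T'$. The
divisor $K_{Y/T'}+\Delta_Y$ is nef.
\end{thm}

The first statement is the properness of the moduli stack \cite{kol2}, and the
second follows from \cite[Theorem 1.11]{fuj}. In a stable family, if $Y_0$ is
the inverse image of a prime divisor of $T'$, then $(Y,\Delta_Y+Y_0)$ is log
canonical over the generic point of that divisor.

\begin{lem}[{\cite[Lemma 3.2]{hmx1}}]\label{lem-hmx}
Let $W$ be a normal projective variety of dimension $n$, let $|H|$ be a base
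point free linear system defining a birational morphism, and put $G=(4n+2)H$.
For every reduced divisor $D$ we have $D\cdot G^{n-1}\leq 2^n\vol(K_W+D+G)$.
\end{lem}

\subsection{The cotangent sheaf of a pair}\label{sec-cot}
Let $(W,M)$ be an snc pair and $\rho:\tilde W\to W$ a Kawamata cover adapted
to $M$. If locally $M=\sum m_i\{z_i=0\}$, then the forms $z_i^{-m_i}dz_i$,
$1\leq i\leq n$, generate a locally free sheaf $\tilde\Omega$ on $\tilde W$.
It contains $\rho^*\Omega_W$ and has determinant $\rho^*(K_W+M)$. Given a
movable curve class $\gamma$ on $W$, we take degrees and slopes on $\tilde W$
with respect to $\rho^*\gamma/\deg\rho$.

\begin{thm}[\cite{cp}]\label{thm-cp}
If $K_W+M$ is pseudo-effective, then every torsion free quotient of
$\tilde\Omega$ has non-negative degree, for every movable class $\gamma$.
\end{thm}

Harder--Narasimhan filtrations exist for movable classes, and the maximal
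slope $\mu_{\max}$ is additive under reflexive tensor products \cite{gkp}. A
divisor is pseudo-effective if and only if it has non-negative degree on all
movable classes, and it suffices to test covering families of curves
\cite{bdpp}.

\subsection{Searching for witnesses}
A \emph{presentation} of a finite collection of projective schemes, morphisms,
divisors and maps of coherent sheaves is a list of homogeneous polynomials
defining them, together with finitely many rational numbers, such as the
coefficients of the divisors. Morphisms are given by their graphs. A
presentation has \emph{complexity} at most $c$ if its length, the number of
variables, the degrees, and the heights of the rational numbers are at most
$c$. Such presentations are the complex points of a finite union $A_c$ of
affine spaces over $\QQ$.

We call a property of presentations \emph{constructible} if from $c$ one can
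compute a constructible subset of $A_c$, defined over $\QQ$, whose complex
points are the presentations with that property. The basic operations on
polynomial ideals and modules (syzygies, elimination, quotients, primary
decomposition) have computable degree bounds \cite{sei}, and elimination of
quantifiers over algebraically closed fields is effective. Hence the
properties expressed by these operations are constructible. Examples are: to
be reduced, irreducible, normal, $S_2$, nodal in codimension one, or
nonsingular; to have normal crossings; to be a finite or a birational
morphism; to be an isomorphism of sheaves; and to have given Hilbert
polynomials, multiplicities or intersection numbers.

Other properties become constructible when we add more data, which we call a
\emph{witness}. A presentation of a stable pair will always include an integer
$\nu>0$, an isomorphism $\cO_X(1)\cong\cO_X(\nu(K_X+\Delta))$, the
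normalization, and a log resolution of it. With this convention it is a
constructible property to be a stable pair.

\begin{lem}\label{lem-search}
Let $P(x)$ and $Q(x,y)$ be constructible properties. Suppose that every $x$
satisfying $P$ has a witness $y$ satisfying $Q(x,y)$. Then from $c$ one can
compute $c'$ such that every $x$ of complexity at most $c$ satisfying $P$ has
a witness of complexity at most $c'$.
\end{lem}

\begin{proof}
Let $S\subset A_c$ be the set defined by $P$, and let $S_j\subset S$ consist
of the points that have a witness of complexity at most $j$. The $S_j$ form an
increasing sequence of constructible sets over $\QQ$. They cover all points of
$S$, closed or not, because every residue field of $A_c$ embeds in $\CC$. By
Noetherian induction $S_j=S$ for some $j$. We compute $S_1,S_2,\dots$ until
this equality holds.
\end{proof}

The same procedure works uniformly when $P$ and $Q$ depend computably on
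further parameters, such as $n$ and $d$.

\begin{lem}\label{lem-list}
Given $n,d,c$, consider the snc pairs $(W,\Gamma)$ of dimension $n$ and
complexity at most $c$, with coefficients in $\Phi(d)$ and with $K_W+\Gamma$
big. One can compute the finite set of their volumes, and a bound for the
complexity of their log canonical models.
\end{lem}

\begin{proof}
For an arbitrary snc pair we allow two kinds of witnesses.
\begin{enumerate}
\item[(a)] A normal stable pair $(Y,\Gamma_Y)$, a birational contraction
$W\dashrightarrow Y$ taking $\Gamma$ to $\Gamma_Y$, and a common resolution
$p,q$ such that $p^*(K_W+\Gamma)-q^*(K_Y+\Gamma_Y)$ is effective and
$q$-exceptional.
\item[(b)] A nonsingular projective $W'$ with a generically finite surjection
$p:W'\to W$ and a surjection $q:W'\to\PP^{n-1}$ such that
$p^*(K_W+\Gamma)\cdot q^*\cO(1)^{n-1}\leq 0$.
\end{enumerate}
In case (a), $(Y,\Gamma_Y)$ is the log canonical model, and the volume can be
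read off from its degree. In case (b), $K_W+\Gamma$ is not big.

A witness always exists. If $K_W+\Gamma$ is big, we use
Theorem~\ref{thm-gmm}. If it is not pseudo-effective, it is negative on a
covering family of curves. In the remaining case, take general complete
intersection curves in general fibers of the Iitaka fibration of a good
minimal model. They miss any given subset of codimension two, so they give a
covering family on $W$ on which $K_W+\Gamma$ has degree zero. In the last two
cases we cut the parameter space down to dimension $n-1$ and obtain (b). Now
apply Lemma~\ref{lem-search}.
\end{proof}

\section{Seshadri constants of stable pairs}

In this section $(X,\Delta)$ is a normal irreducible stable pair of dimension
$n$ with coefficients in $\Phi(d)$, and $L=K_X+\Delta$. We denote by
\[ \varepsilon=\inf_{C\ni x}\frac{L\cdot C}{\mult_x C} \]
the Seshadri constant of $L$ at a very general point $x$. Let $0<v_0\leq 1$ be
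a rational lower bound for the sets $\Vol(r,d)$, $1\leq r<n$. Choose an
integer $\beta>24\,n\,4^n\,n!/v_0$ and put
\[ \alpha_1=2,\qquad \alpha_{i+1}=\beta\alpha_i^{\,n+1},\qquad
\alpha=\alpha_n. \]

\begin{thm}\label{thm-sesh}
We have $\varepsilon>\alpha^{-1}\min\{1,(L^n)^{1/n}\}$.
\end{thm}

Suppose that the theorem is false. Choose a rational number $e$ with
$e<\varepsilon<2e$, and let $a_i=\alpha_ie$. Then
\[ \varepsilon<a_1<\dots<a_n<\min\{1,(L^n)^{1/n}\}. \]
Below, $k$ is a sufficiently divisible integer. Let
$S_k(x,j)\subset H^0(X,kL)$ be the space of sections of multiplicity at least
$j$ at $x$. For rational $a>0$, let $Z_a(x)$ be the intersection over $k$ of
the base loci of $S_k(x,ka)$. It increases with $a$, and it equals the base
locus for any one sufficiently divisible $k$. Since $x$ is very general, the
spaces $S_k(\cdot,j)$ form vector bundles near $x$, and $Z_a(x)$ is a fiber of
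a closed set $\cZ_a\subset X\times X$ whose components dominate the first
factor.

The set $Z_{a_1}(x)$ contains a curve through $x$ because $a_1>\varepsilon$,
and $Z_{a_n}(x)\neq X$ because $a_n^n<L^n$. So two consecutive sets
$Z_{a_i}(x)$ and $Z_{a_{i+1}}(x)$ have the same dimension $r$ at $x$, with
$1\leq r<n$. Write
\[ a=a_i,\qquad b=a_{i+1}=\beta(a/e)^na,\qquad t=n-r, \]
and let $V$ be an $r$-dimensional component of $Z_a(x)$ through $x$. It is a
component of $Z_c(x)$ for every rational $c\in[a,b]$. Note that $2a\leq b<1$.

\begin{lem}\label{lem-fib}
\begin{enumerate}
\item Every section in $S_k(x,j)$ has multiplicity at least $j-ka$ along $V$.
\item $V$ is the closure of the fiber through $x$ of a dominant rational map
$X\dashrightarrow T$ that does not depend on $x$.
\item We have $L^r\cdot V\leq 2^na^r$, and the codimension $h_k$ of
$S_k(x,kb)$ in $H^0(X,kL)$ satisfies
$\liminf h_k/k^n\geq (b/2)^te^r/n!$.
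\end{enumerate}
\end{lem}

\begin{proof}
(1) (cf.\ \cite[Proposition 2.3]{ekl}.) Let $\cV$ be a component of $\cZ_a$
containing $\{x\}\times V$. It contains $(x,x)$, hence the diagonal, so it
dominates the second factor. Extend the given section to a family
$s(u,\cdot)\in S_k(u,j)$ for $u$ near $x$. Its derivatives in $u$ of order at
most $j-ka$ lie in $S_k(u,ka)$, so they vanish on $\cV$. At a general point of
$\cV$ the second projection is submersive, so the directions of $u$ span the
normal space of $\cV$. Therefore $s$ has multiplicity at least $j-ka$ along
$\cV$. Now restrict to $u=x$.

(2) A very general point $y\in V$ is a very general point of $X$. By (1) we
have $S_k(x,2ka)\subset S_k(y,ka)$, so $Z_a(y)\subset Z_{2a}(x)$. Near $y$ the
latter set equals $V$. Since $Z_a(y)$ has dimension $r$ at $y$, its only
component through $y$ is $V$. Thus, for very general $y\in X$, the set
$Z_a(y)$ has a unique component $V(y)$ through $y$, and $V(y')=V(y)$ for very
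general $y'\in V(y)$. The required map sends $y$ to the point $[V(y)]$ of the
Chow variety.

(3) For rational $c\in(a,b]$ let $w(c)=\lim n!\dim S_k(x,kc)/k^n$. Counting
conditions gives $w(c)\geq L^n-c^n>0$. We claim that
\begin{equation}\label{eq-bezout}
L^n-w(c)\geq (c-a)^t\,(L^r\cdot V).
\end{equation}
Let $P_k$ be the moving part of $S_k(x,kc)$ on a resolution of its base ideal.
Intersect $r$ general members of $|kL|$ with $t$ general members of
$S_k(x,kc)$. There are $(kL)^r\cdot P_k^t\geq P_k^n$ intersection points
outside the base locus. Since $V$ is a component of the base locus, there are
also $k^r(L^r\cdot V)$ isolated intersection points on $V$. They are
nonsingular points of $X$, and by (1) each has intersection multiplicity at
least $(k(c-a))^t$. The refined B\'ezout theorem \cite[Chapter 12]{ful} gives
\[ k^nL^n\geq P_k^n+k^n(c-a)^t(L^r\cdot V). \]
As $P_k^n/k^n$ tends to $w(c)$ \cite[Theorem 11.4.11]{laz}, this proves
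\eqref{eq-bezout}.

For $c=2a$ we get $a^t(L^r\cdot V)\leq(2a)^n$, which is the first assertion.
The second follows from $c=b$, because
$L^r\cdot V\geq\varepsilon^r\geq e^r$ \cite[Proposition 5.1.9]{laz}.
\end{proof}

Take $T$ nonsingular and projective, and choose a log resolution
$\pi:W\to X$ on which the map becomes a morphism $f:W\to T$. Put $M=M_W$. We
use the letters $L$ and $V$ also for $\pi^*L$ and for the general fiber of
$f$. Let $\cF$ be the foliation by the fibers, so that $K_\cF$ is the
determinant of the quotient of $\Omega_W$ by the saturation of $f^*\Omega_T$.
Let $M^h$ be the part of $M$ that dominates $T$, and set
\[ R=K_\cF+M^h. \]

Near a general point of any prime divisor $S\subset W$ there are analytic
coordinates in which the leaves of $\cF$ are the level sets of
$z_1,\dots,z_t$. If $S$ dominates $T$, it is transverse to the leaves and we
may take $S=\{z_n=0\}$. Otherwise $S$ is a union of leaves and we may take
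$S=\{z_1=0\}$.

Define
\[ \theta=\frac{(e/a)^n}{2^{n+1}\,n!},\qquad C=\frac{12n}{\theta b}>1. \]
Then $\theta b=\beta a/(2^{n+1}n!)$, so the choice of $\beta$ gives
\begin{equation}\label{eq-const}
\theta b\geq 4na,\qquad 2^naC<v_0.
\end{equation}

\begin{lem}\label{lem-jets}
The divisor $C(K_W+M)-R$ is pseudo-effective.
\end{lem}

\begin{proof}
Fix a movable class $\gamma$, and put $\kappa=(K_W+M)\cdot\gamma$ and
$\lambda=R\cdot\gamma$. We have $0\leq L\cdot\gamma\leq\kappa$. We must show
that $\lambda\leq C\kappa$, so we may assume that $\lambda>\kappa$.

With the notation of Section~\ref{sec-cot}, let $\cN$ be the saturation of
$\rho^*f^*\Omega_T$ in $\tilde\Omega$, and let $\cQ=\tilde\Omega/\cN$. The
coordinates above show that $\det\cQ=\rho^*R$. Hence $\deg\cQ=\lambda$ and
$\deg\cN=\kappa-\lambda$. Let $\cN/\cN_1$ be the last quotient in the
Harder--Narasimhan filtration of $\cN$. By Theorem~\ref{thm-cp}, subsheaves of
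$\tilde\Omega$ have degree at most $\kappa$, and subsheaves of $\cQ$ have
degree at most $\lambda$. Thus
\[ \mu_{\max}(\cN_1)\leq\kappa,\qquad
\mu_{\max}(\cN/\cN_1)\leq-\frac{\lambda-\kappa}{n},\qquad
\mu_{\max}(\cQ)\leq\lambda. \]
Outside codimension two, $\Sym^j\tilde\Omega$ has a filtration, first by $i_3$
and then by $i_2$, with quotients
\begin{equation}\label{eq-pieces}
\Sym^{i_1}\cN_1\otimes\Sym^{i_2}(\cN/\cN_1)\otimes\Sym^{i_3}\cQ,
\qquad i_1+i_2+i_3=j.
\end{equation}
The maximal slope of such a quotient is at most
$i_1\kappa-i_2(\lambda-\kappa)/n+i_3\lambda$.

Let $\cJ$ be the image of $H^0(W,kL)\otimes\cO_W$ in the bundle of jets of
order $kb-1$ of $kL$. It has rank $h_k$. It is globally generated, so
$\deg\cJ\geq0$. The order of vanishing filters $\cJ$ with quotients
\[ \cG_j\subset\Sym^j\Omega_W\otimes\cO(kL),\qquad 0\leq j<kb, \]
and the fiber of $\cG_j$ at $x$ consists of the terms of degree $j$ of the
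sections in $S_k(x,j)$. Give
$\rho^*\cG_j\subset\Sym^j\tilde\Omega\otimes\rho^*\cO(kL)$ the induced
filtration. By Lemma~\ref{lem-fib}(1), only the quotients with $i_3\leq ka$
are non-zero.

Counting monomials, the sheaves \eqref{eq-pieces} with $j<kb$, $i_3\leq ka$
and $i_2<\theta kb$ have total rank at most
\[ (\theta kb+1)(kb)^{t-1}(ka+1)^r=(\theta b^ta^r+o(1))\,k^n. \]
We have $\theta b^ta^r\leq\frac14(b/2)^te^r/n!$. So by Lemma~\ref{lem-fib}(3),
for large $k$ at least half of the rank of $\rho^*\cJ$ lies in quotients with
$i_2\geq\theta kb$. Adding the degrees of all the quotients, we find
\[ 0\leq\frac{\deg\cJ}{k\,h_k}\leq
\kappa+b\kappa+a\lambda-\frac{\theta b}{2n}(\lambda-\kappa). \]
By \eqref{eq-const} and $b<1$, this gives
$\theta b\lambda/(4n)\leq3\kappa$, that is, $\lambda\leq C\kappa$.
\end{proof}

\begin{lem}\label{lem-pos}
We have $\vol(K_V+M|_V)\leq C^r(L^r\cdot V)$.
\end{lem}

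\begin{proof}
The divisor $K_V+M|_V$ is big, since $K_W+M$ is. By Theorem~\ref{thm-gmm}, the
log canonical models of the fibers form a stable family over a dense open
subset of $T$. Extend it to $(Y,\Delta_Y)\to T'$ by Theorem~\ref{thm-family}.
Let $W'$ be a resolution of $Y$ on which the generically finite map
$g:W'\to W$ is a morphism, and let $P$ be the pullback of $K_{Y/T'}+\Delta_Y$
to $W'$. Then $P$ is nef. A general fiber $V'$ of $W'\to T'$ is birational to
$V$, and $P^r\cdot V'=\vol(K_V+M|_V)$.

Represent $g^*R$ and $P$ by means of the same rational relative volume form.
We claim that $g^*R-P$ has non-negative coefficient along every prime divisor
$S'$ whose image $S=g(S')$ is a divisor. If $S$ dominates $T$, this is the
inequality defining the log canonical model of the generic fiber.

Otherwise $S$ and $S'$ induce divisorial valuations on $T$ and $T'$. Blowing
up the bases and pulling back the family does not change the coefficient, so
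we may assume that they are given by divisors $S_0\subset T$ and
$S_0'\subset T'$. Let $\tau$ generate $\cO(K_T+S_0)$ at the generic point of
$S_0$; it also generates $\cO(K_{T'}+S_0')$ at the generic point of $S_0'$.
Let $\xi$ generate $\cO(K_\cF)$ at the generic point of $S$. In the
coordinates above, $f^*\tau$ is a unit times
$d\log z_1\wedge dz_2\wedge\dots\wedge dz_t$. Hence $\tau\wedge\xi$ has a pole
of order exactly one along $S$, and therefore along $S'$. Now let $\omega$
generate $\cO(m(K_{Y/T'}+\Delta_Y))$ at the center of $S'$ on $Y$. Then
$\tau^m\omega$ generates $\cO(m(K_Y+\Delta_Y+Y_0))$ there, where $Y_0$ is the
inverse image of $S_0'$. This pair is log canonical, so $\tau^m\omega$ has a
pole of order at most $m$ along $S'$. Thus $\omega/\xi^m$ is regular along
$S'$, which proves the claim.

By the claim and Lemma~\ref{lem-jets}, there is an effective divisor $E$ on
$W'$, whose image in $X$ has codimension at least two, such that $Cg^*L+E-P$
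is pseudo-effective. For rational $C'>C$ the divisor $C'g^*L+E-P$ is big,
hence $\QQ$-linearly equivalent to some $F\geq0$. Let $h:W'\to X'$ be the
birational part of the Stein factorization of $W'\to X$. Then $-(F-E)$ is
$h$-nef and $h_*(F-E)\geq0$, so $F-E\geq0$ by the negativity lemma. Thus
$C'g^*L-P$ is $\QQ$-linearly equivalent to an effective divisor. Restricting
the two nef divisors $C'g^*L$ and $P$ to $V'$ gives
$P^r\cdot V'\leq C'^{\,r}(L^r\cdot V)$. Let $C'$ tend to $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sesh}]
The snc pair $(V,M|_V)$ has dimension $r<n$ and coefficients in $\Phi(d)$. By
Lemmas~\ref{lem-pos} and \ref{lem-fib}(3), and by \eqref{eq-const},
\[ v_0\leq\vol(K_V+M|_V)\leq 2^n(aC)^r\leq 2^naC<v_0. \]
This is a contradiction.
\end{proof}

\section{Proof of effective boundedness}

We keep the notation $(X,\Delta)$, $L$, $v_0$, $\alpha$ from the beginning of
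the previous section. We write $D\preceq D'$ if $D'-D$ is $\QQ$-linearly
equivalent to an effective divisor. The next lemma follows
\cite[Section 3]{hmx1}.

\begin{lem}\label{lem-bir}
Let $k$ be a multiple of $d$ with $k\geq 2n\alpha/\min\{1,(L^n)^{1/n}\}$.
\begin{enumerate}
\item The system $|\lfloor(k+1)L\rfloor|$ is birational, and
$0\preceq K_X+(n+1)(k+1)L$.
\item Given $n,d,v_0$ and a rational number $u>0$, one can compute $c$ with
the following property. If $L^n\leq u$, there is an snc pair $(Z,B)$ of
complexity at most $c$ such that $Z$ is birational to $X$, $B$ is reduced, and
$M_Z\leq B$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\pi:W\to X$ be a log resolution. We have $k\varepsilon>2n$ by
Theorem~\ref{thm-sesh}. So on the blowup of two very general points $x,y$, the
divisor $k\pi^*L-nE_x-nE_y$ is nef and big. By Kawamata--Viehweg vanishing,
$|K_W+\lceil k\pi^*L\rceil|$ separates $x$ and $y$. After blowing up $W$, the
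moving part $|H|$ of this system is free and birational.

For a coefficient $\delta=1-j/(dm)$ of $\Delta$ we have
$k\delta\in\frac1m\ZZ$, so
$\lceil k\delta\rceil\leq k\delta+1-1/m\leq(k+1)\delta$. Hence
$K_X+\lceil kL\rceil\leq(k+1)L$. This proves birationality and gives
$H\preceq(k+1)\pi^*L$. The ramification formula for a general projection
$W\to\PP^n$ gives $0\preceq K_W+(n+1)H$, and (1) follows.

For (2), take $k$ as small as possible. Then
\[ H^n\leq(k+1)^nL^n\leq(2n\alpha+d+1)^n\max\{1,u\}. \]
By (1), $\Delta=L-K_X\preceq(n+2)(k+1)L$. Also
$\lceil\Delta\rceil\leq2d\Delta$. Therefore
\[ \pi_*\big(K_W+\lceil M_W\rceil+(4n+2)H\big)\preceq
\big(2d(n+2)+4n+3\big)(k+1)L, \]
and Lemma~\ref{lem-hmx} gives an explicit bound for
$\lceil M_W\rceil\cdot H^{n-1}$.

A general subsystem of $|H|$ defines a birational morphism from $W$ to a
hypersurface $Z_0\subset\PP^{n+1}$ of degree $H^n$. The images of the
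components of $M_W$ that are not contracted lie in a hypersurface section
$B_0\subsetneq Z_0$ of bounded degree. As a witness for $(Z_0,B_0)$ take a
resolution $Z\to Z_0$ with a reduced snc divisor $B$ that contains the inverse
image of $B_0$ and all contracted divisors. By Lemma~\ref{lem-search} there is
one of computably bounded complexity. A prime divisor of $Z$ outside $B$ is a
divisor on $W$ and is not a component of $M_W$. Hence $M_Z\leq B$.
\end{proof}

\begin{lem}\label{lem-approx}
Given $n,d,v_0$ and rational numbers $u,\eta>0$, one can compute $c$ with the
following property. If $L^n\leq u$, there is an snc pair $(W,\Gamma)$ of
complexity at most $c$, with coefficients in $\Phi(d)$, such that $W$ is
birational to $X$, $M_W\leq\Gamma$, and
\[ L^n\leq\vol(K_W+\Gamma)\leq L^n+\eta. \]
\end{lem}

\begin{proof}
Take $(Z,B)$ from Lemma~\ref{lem-bir}. By Lemma~\ref{lem-search}, there is a
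very ample divisor $A$ on $Z$, with $A^n$ computably bounded, such that
$|A-B|$ and $|A-K_Z-B|$ are non-empty. Using this bound, fix an integer $N$
with $nA^n/N\leq\eta$.

There is a birational morphism $p:W\to Z$, an isomorphism over $Z\setminus B$,
such that $(W,B_W)$ is an snc pair for $B_W=(p^*B)_{\rm red}$, and such that
the multiplicities in $p^*B$ of any two components that meet add up to at
least $N$. Indeed, blow up a stratum of codimension two for which this sum has
its least value $s$. The new divisor has multiplicity $s$, so the new strata
have larger sums, and the number of strata with sum $s$ drops. We repeat this
until $s\geq N$. By Lemma~\ref{lem-search} we can choose $p$ of computably
bounded complexity.

We have $M_W\leq B_W$. Let $\Gamma$ be obtained from $M_W$ by raising to $1$
all coefficients greater than $1-1/N$. The coefficients of $\Gamma$ have
denominators at most $dN$, so the complexity of $(W,\Gamma)$ is computably
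bounded. The first inequality of the lemma follows from \eqref{eq-incl}.

Put $\Theta=\Gamma-\frac1Np^*B$, so that $\Theta\leq M_W$. If $E$ is an
exceptional divisor over $W$, its log discrepancy satisfies
\[ a(E;W,\Theta)\geq a(E;W,B_W)+\tfrac1N\ord_E(p^*B)\geq1. \]
Indeed, $a(E;W,B_W)$ is a non-negative integer. If it is zero, the center of
$E$ lies in two components of $B_W$, and then $\ord_E(p^*B)\geq N$. So a
section of $m(K_W+\Theta)$, viewed as a pluricanonical form, is regular along
every exceptional divisor over $W$, and its poles on $W$ are bounded by
$mM_W$. It is therefore a section of $m(K_X+\Delta)$. With $D=K_W+\Gamma$, we
get
\[ L^n\geq\vol(K_W+\Theta)\geq\vol\big(D-\tfrac1Np^*A\big). \]

Let $A_1\in|A|$ be general. For $i\geq0$, the sections of $mD-ip^*A$ are
sections of $m(K_Z+B)-iA$ on $Z$. Hence their restrictions to $p^*A_1$ span a
space of dimension at most $h^0(A_1,mA)$. Summing over $0\leq i<m/N$ gives
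\[ \vol(D)-\vol\big(D-\tfrac1Np^*A\big)\leq nA^n/N\leq\eta. \qedhere \]
\end{proof}

\begin{lem}[cf.\ {\cite[Section 2.2]{hmx3}}]\label{lem-equal}
If $\vol(K_W+\Gamma)=L^n$ in the previous lemma, then $(X,\Delta)$ is the log
canonical model of $(W,\Gamma)$.
\end{lem}

\begin{proof}
Let $(Y,\Gamma_Y)$ be the log canonical model and $L'=K_Y+\Gamma_Y$, with
compatible canonical divisors. Pull $L$ and $L'$ back to the normalized graph
of $X\dashrightarrow Y$. There $L+L'$ is ample, and $G=L'-L$ is effective by
\eqref{eq-incl}. All terms of
\[ 0=L'^{\,n}-L^n=\sum_{i=0}^{n-1}G\cdot L^i\cdot L'^{\,n-1-i} \]
are non-negative, so they vanish. Thus $G\cdot(L+L')^{n-1}=0$ and $G=0$. Hence
$X\cong Y$ and $\Delta=\Gamma_Y$.
\end{proof}

Let $F(u,\eta)\subset\Vol(n,d)$ be the finite set of volumes that
Lemma~\ref{lem-list} computes for the number $c$ of Lemma~\ref{lem-approx}.
Once $v_0$ is known we can compute this set, and
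\begin{equation}\label{eq-F}
F(u,\eta)\cap[w,w+\eta]\neq\emptyset
\quad\text{for all } w\in\Vol(n,d),\ w\leq u.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-vol}]
The algorithm is recursive in $n$. Its output for $v=0$ in dimensions less
than $n$ gives $v_0$; for $n=1$ we take $v_0=1$.

Put $u=v+1$, and compute $F(u,\eta)$ for $\eta=\frac12,\frac14,\dots$ until
\[ F(u,\eta)\cap(v,v+2\eta]=\emptyset. \]
This happens after finitely many steps by Theorem~\ref{thm-dcc}. Then
\eqref{eq-F} shows that $\Vol(n,d)$ does not meet $(v,v+\eta]$, and that
$v\in\Vol(n,d)$ if and only if $v\in F(u,\eta)$.

For $v=0$ we obtain a lower bound $0<v_1\leq1$ for $\Vol(n,d)$. Let $k$ be a
multiple of $d$ with $k\geq2n\alpha/v_1$. Then Lemma~\ref{lem-bir}(1) applies
to all our pairs with this $k$, and we can take $m=k+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Compute $v_0$ and $v_1$ as above, and fix an integer $\ell\geq v/v_1$. Let
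$\Sigma(\eta)$ be the set of sums of at most $\ell$ elements of $F(v,\eta)$,
repetitions allowed. Compute it for $\eta=\frac12,\frac14,\dots$ until
\[ \Sigma(\eta)\cap(v,v+\ell\eta]=\emptyset. \]
This happens because the sums of at most $\ell$ elements of $\Vol(n,d)$ again
satisfy the descending chain condition.

Now let $(X,\Delta)$ be any stable pair as in the theorem. Its normalization
$(\bar X,\bar D+\bar\Delta)$ has at most $\ell$ components. They are normal
stable pairs with coefficients in $\Phi(d)$, and their volumes add up to $v$.
Apply Lemma~\ref{lem-approx} to each of them. The volumes of the resulting snc
pairs add up to an element of $\Sigma(\eta)\cap[v,v+\ell\eta]$, hence to $v$.
So each component has the same volume as its snc pair, and by
Lemma~\ref{lem-equal} it is the log canonical model of that pair.
Lemma~\ref{lem-list} now gives a computable bound for the complexity of
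$(\bar X,\bar D,\bar\Delta)$.

It remains to glue. Consider all triples $(\bar X,\bar D,\bar\Delta)$ of this
complexity with $(\bar X,\bar D+\bar\Delta)$ normal and stable and $\bar D$
reduced. As a witness take the normalization $\bar D^\nu\to\bar D$, the
different (which is read off from the log resolution), and an embedding of
$\bar D^\nu$ by the complete linear system of a multiple of
$K_{\bar D^\nu}+\Diff\bar\Delta$. Lemma~\ref{lem-search} bounds the complexity
of a witness. An involution that preserves the different is linear in this
embedding. So the data $(\bar X,\bar D,\bar\Delta,\tau)$ of
Theorem~\ref{thm-glue} have computably bounded complexity, and the conditions
on $\tau$ are constructible.

By Theorem~\ref{thm-glue}, each such datum comes from a stable pair, unique up
to isomorphism. Take this pair, with the normalization morphism, as a witness,
and apply Lemma~\ref{lem-search} once more. We obtain $c$ such that every pair
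in the theorem has a presentation of complexity at most $c$. A presentation
includes a very ample multiple of $K_X+\Delta$, so $\nu=c!$ satisfies (1). For
(2), take the subset of $A_c$ consisting of the stable pairs of dimension $n$
and volume $v$ with coefficients in $\Phi(d)$.
\end{proof}

\subsection{Log canonical thresholds}
We finish with the proof of Corollary~\ref{cor-lct}. It is the passage between
local and global statements in \cite{hmx2}, with the constants followed
through.

\begin{proof}[Proof of Corollary~\ref{cor-lct}]
Replace $d$ by a multiple so that $dt_0\in\ZZ$. By Lemma~\ref{lem-bir}(1) and
Theorem~\ref{thm-vol}, we can compute $q$ such that $K_X+q(K_X+\Delta)$ is big
for all normal irreducible stable pairs of dimension at most $n$ with
coefficients in $\Phi(d)$. Equivalently, $K_X+\frac{q}{q+1}\Delta$ is big. Put
\[ \delta=\min\Big\{\frac1{2d^2},\ \frac{t_0}{q+1}\Big\}. \]

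Call a family of divisors $B(t)=B(0)+tG$ on $X$ \emph{admissible} if
$K_X+B(0)$ and $G$ are $\QQ$-Cartier, and each coefficient of $B(t)$ has the
form
\[ 1-\frac{1-i/d-jt}{m} \]
with integers $i,j\geq0$ and $m\geq1$. The family $\Delta+tG$ of the corollary
is admissible. Suppose that $\dim X\leq n$, and that $(X,B(s))$ is log
canonical for a rational $s\in(t_0-\delta,t_0)$. We prove by induction on
$\dim X$:
\begin{enumerate}
\item[(A)] $(X,B(t_0))$ is log canonical;
\item[(B)] if $X$ is projective and $K_X+B(s)\equiv0$, then $G=0$.
\end{enumerate}
The corollary follows from (A).

From $i/d+js\leq1$ we get $j<2d$, hence $i/d+jt_0<1+1/d$, hence
$i/d+jt_0\leq1$. So the coefficients of $B(t_0)$ lie in $\Phi(d)$. This proves
(A) for curves.

Assume (A) in dimensions up to $\dim X$, and suppose that (B) fails. Pass to a
$\QQ$-factorial dlt model, giving the exceptional divisors the constant
coefficient $1$. For $s'$ slightly less than $s$, a $(K+B(s'))$-minimal model
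program ends with a Mori fiber space \cite{bchm}. On its general fiber $F$ we
obtain an admissible family such that $(F,B(s))$ is log canonical,
$K_F+B(s)\equiv0$, and $G$ is ample. By (A), $(F,B(t_0))$ is a stable pair.
But
\[ B(s)\geq\frac{s}{t_0}B(t_0)\geq\frac{q}{q+1}B(t_0), \]
so $K_F+B(s)$ is big. This is a contradiction.

Assume (B) in dimensions less than $\dim X$, and suppose that (A) fails.
Increase $s$ to the log canonical threshold, which is still less than $t_0$.
Some divisor of log discrepancy zero then has positive multiplicity along $G$.
It is exceptional, because the coefficients of $B(t_0)$ are at most $1$. Let
$\pi:Y\to X$ be a $\QQ$-factorial dlt model that extracts it, and write
$\pi^*G=G'+E$, where $G'$ is the strict transform and $E\neq0$. By
\cite[Lemma 3.6.2]{bchm}, some component $S$ of $E$ is covered by contracted
curves on which $E$ is negative, and hence $G'$ is positive. Let $F$ be a
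general fiber of the Stein factorization of $S\to\pi(S)$. Give the exceptional
divisors the constant coefficient $1$ and apply adjunction. We obtain a
non-constant family $B_F(t)$ such that $(F,B_F(s))$ is log canonical and
$K_F+B_F(s)\equiv0$.

The coefficients of $B_F(t)$ have the form $1-(1-\sigma)/m'$, where $\sigma$
is a sum of coefficients on $Y$, with repetitions, and $\sigma\leq1$ at $t=s$.
If two summands have $m\geq2$, then $\sigma$ is the constant
$\frac12+\frac12$. Otherwise $1-\sigma=(1-i/d-jt)/m$ for suitable $i,j,m$. So
$B_F(t)$ is admissible, and this contradicts (B).
\end{proof}

\end{document}
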